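\documentclass[a4paper,10pt,parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Hm}{\mathcal H^{n-2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmax}{T_{\max}}
\newcommand{\intom}{\int_\Omega}
\newcommand{\ombar}{\overline\Omega}

\begin{document}
\title{Finite-time blow-up on rings in the fully parabolic Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider the Neumann problem for
\begin{align}\tag{$\star$}
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v),\\
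\tau v_t=\Delta v-v+u
\end{cases}
\end{align}
with arbitrary $\tau>0$ in a smooth, bounded, axially symmetric domain $\Omega\subset\R^n$, $n\ge3$. We construct open sets of axially symmetric initial data whose solutions blow up at a finite time $\tmax$ precisely on an $(n-2)$-dimensional sphere $\Gamma$, which is a circle if $n=3$. This sphere can be placed arbitrarily close to any given sphere in $\Omega$ that is obtained by rotating a point about the axis. Moreover,
\[
u(\cdot,t)\overset{*}{\rightharpoonup} m\,\Hm|_\Gamma+U\,\mathrm dx\qquad\text{as }t\nearrow\tmax,
\]
where $m\ge8\pi$ can be made arbitrarily close to $8\pi$. Near $\Gamma$, the profile satisfies $U\le Cd^{-2}\ln\frac1d$ with $d=\operatorname{dist}(\cdot,\Gamma)$.\\[2pt]
\textbf{Key words:} blow-up set; chemotactic collapse; axial symmetry\\
\textbf{AMS Classification (2020):} 35B44 (primary); 35B40, 35K51, 92C17 (secondary)
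\end{abstract}

\section{Introduction}
Once it is known that solutions of the Keller--Segel system \cite{KS}
\begin{align}\label{KS}\tag{KS}
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v)&\text{in }\Omega\times(0,T),\\
\tau v_t=\Delta v-v+u&\text{in }\Omega\times(0,T),\\
\partial_\nu u=\partial_\nu v=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0,\ v(\cdot,0)=v_0&\text{in }\Omega
\end{cases}
\end{align}
can blow up, one would like to know on which sets they do so. Here $u$ is the density of a cell population, $v$ is the concentration of an attractant secreted by the cells, $\tau>0$, and $\Omega\subset\R^n$ is a smooth, bounded domain.

For $n=2$, radial solutions collapsing to a Dirac mass $8\pi\delta_0$ were found in \cite{HV}; see also \cite{Miz}. Every isolated interior blow-up point then carries mass at least $8\pi$ \cite{NSS}. In balls of dimension $n\ge3$, radial data of sufficiently low energy lead to finite-time blow-up \cite{W13}, and a recent criterion of this type can be found in \cite{LZ}. All these solutions blow up at one point only. Indeed, radial solutions always stay bounded away from the origin, and they converge there to a blow-up profile \cite{W20}.

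In three dimensions, however, cells may also collapse onto curves. Such filaments have been studied formally and numerically in connection with bacterial patterns \cite{BB}. Rigorous results are available for the parabolic--elliptic simplification on $\R^3$, in which the second equation reads $0=\Delta v+u$. By a spectral and modulation analysis, Hou, Nguyen and Song \cite{HNS} constructed a solution which blows up on a circle. Buseghin, D\'avila, del Pino and Musso \cite{BDPM} obtained several circles by a gluing method. Both papers also determine the blow-up rate. Their standing rings differ from the collapsing shells in \cite{CGMN} and the anisotropic solutions in \cite{CNNZ}, which become singular at a single point.

For the fully parabolic system, ring-shaped blow-up has been observed numerically (see comment (vi) on Theorem~1 in \cite{HNS}), but we are not aware of a proof. Apart from planar solutions extended trivially to product domains, we know of no published example of a solution to \eqref{KS} whose blow-up set has positive dimension. We show that ring blow-up does occur, for all $n\ge3$ and all $\tau>0$, and for an open set of axially symmetric data.

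\textbf{Main results.}
Let $n\ge3$ and $\tau>0$. For $x=(x',x_n)\in\R^{n-1}\times\R$ and $y\in(0,\infty)\times\R$ we set
\[
\Pi x:=(|x'|,x_n),\qquad\Gamma_y:=\Pi^{-1}(\{y\}),\qquad a(y):=\Hm(\Gamma_y)=|S^{n-2}|\,y_1^{n-2}.
\]
We call the $(n-2)$-dimensional sphere $\Gamma_y$ a \emph{ring}. Sets and functions are \emph{axially symmetric} if they are invariant under all orthogonal maps of $x'$. Throughout, $\Omega$ is a smooth, bounded, axially symmetric domain, for instance a ball, and
\[
\Omega':=\{y\in(0,\infty)\times\R:\Gamma_y\subset\Omega\}.
\]
Initial data are taken from
\[
\I:=\{(u_0,v_0)\in C^0(\ombar)\times C^2(\ombar):u_0,v_0\text{ are positive and axially symmetric},\ \partial_\nu v_0=0\}.
\]
For such data, \eqref{KS} has a unique maximal classical solution on $[0,\tmax)$, and $u$ is unbounded if $\tmax<\infty$ (see \cite[Section~3]{BBTW}). This solution is positive, axially symmetric and smooth for $t>0$, and $u,v,\nabla v$ are continuous up to $t=0$.

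If $\tmax<\infty$, the \emph{blow-up set} $\B$ consists of all $x\in\ombar$ such that $u$ is unbounded in $(B_r(x)\cap\Omega)\times(0,\tmax)$ for every $r>0$. It is nonempty, compact and axially symmetric. Finally, the energy is
\[
\F(u,v):=\frac12\intom|\nabla v|^2+\frac12\intom v^2-\intom uv+\intom u\ln u.
\]

Our first result is a blow-up criterion which also locates the singularity. Given a nonempty compact set $\Sigma\subset\Omega'$ and $r\ge0$, we write
\[
\Sigma_r:=\{y\in\R^2:\operatorname{dist}(y,\Sigma)\le r\}\quad\text{and}\quad N_r:=\Pi^{-1}(\Sigma_r).
\]

\begin{theorem}\label{th:crit}
Let $\Sigma\subset\Omega'$ be nonempty and compact, let $\delta\in(0,\frac12]$ be such that $\Sigma_{5\delta}\subset\Omega'$, and let $A>0$. Then there is $C>0$ with the following property. If $(u_0,v_0)\in\I$ satisfies
\begin{align}\label{eq:data}
\intom u_0+\intom v_0\le A,\qquad u_0+v_0+|\nabla v_0|+|\Delta v_0|\le A\quad\text{in }\Omega\setminus N_0
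\end{align}
and $\F(u_0,v_0)\le-C$, then
\[
\tmax\le C\mathrm e^{\F(u_0,v_0)/C}\qquad\text{and}\qquad\B\subset N_{2\delta}.
\]
\end{theorem}

Next we describe all axially symmetric finite-time singularities which keep away from the axis and the boundary. These include the ones provided by Theorem~\ref{th:crit}.

\begin{theorem}\label{th:struct}
Let $(u_0,v_0)\in\I$. Suppose that $\tmax<\infty$ and that $\B$ meets neither $\partial\Omega$ nor the axis $\{x'=0\}$. Then $\B$ is the union of finitely many distinct rings $\Gamma_{q_1},\dots,\Gamma_{q_\ell}$. There are $U,V\in C^2(\ombar\setminus\B)$ with $U\in L^1(\Omega)$ and numbers $m_1,\dots,m_\ell\ge8\pi$ such that, as $t\nearrow\tmax$,
\[
u(\cdot,t)\to U\quad\text{and}\quad v(\cdot,t)\to V\qquad\text{in }C^2_{\mathrm{loc}}(\ombar\setminus\B)
\]
and
\begin{align}\label{eq:measure}
u(\cdot,t)\overset{*}{\rightharpoonup}\sum_{i=1}^\ell m_i\,\Hm|_{\Gamma_{q_i}}+U\,\mathrm dx\qquad\text{as measures on }\ombar.
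\end{align}
Moreover, there is $C>0$ such that
\begin{align}\label{eq:profile}
U(x)\le\frac{C}{d^2}\ln\frac1d\qquad\text{whenever }x\in\Omega\text{ and }d:=\operatorname{dist}(x,\B)\in(0,\tfrac12].
\end{align}
\end{theorem}

Combining these theorems with a suitable choice of data yields our main result.

\begin{theorem}\label{th:ring}
Let $p\in\Omega'$, $\eps\in(0,1)$ and $(u_*,v_*)\in\I$. Then there is a nonempty open subset $\mathcal O$ of $\I$ such that every solution of \eqref{KS} with data in $\mathcal O$ satisfies
\[
\tmax<\eps\qquad\text{and}\qquad\B=\Gamma_q\quad\text{for some }q\in\Omega'\text{ with }|q-p|<\eps.
\]
The conclusions of Theorem~\ref{th:struct} hold for these solutions with $\ell=1$ and $8\pi\le m_1<8\pi+\eps$.

The set $\mathcal O$ contains a pair $(u_0,v_0)$ which agrees with $(u_*,v_*)$ outside the $\eps$-neighborhood of $\Gamma_p$ and fulfills $\|u_0-u_*\|_{L^1(\Omega)}\le(8\pi+\eps)a(p)$.
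\end{theorem}

\begin{remark}
(i) If $\Omega$ meets the axis, then $a(p)$ can be made arbitrarily small. In a ball, ring blow-up therefore occurs for arbitrarily small total mass.

(ii) In contrast to \cite{HNS,BDPM}, the data need not be close to a particular profile. Within $N_0$, Theorem~\ref{th:crit} involves only their integrals and their energy.

(iii) We do not determine the blow-up rate, and we do not prove that $m_1$ equals $8\pi$. Nothing is claimed for perturbations which break the axial symmetry.
\end{remark}

\textbf{Plan of the paper.}
As in \cite{W13}, we enforce blow-up by bounding $-\F$ by a sublinear function of the dissipation rate $\D$. The argument there relies on radial symmetry, as do the logarithmic estimates for critical dimensions in \cite{MLL}. In Section~\ref{sec:ineq} we prove that $-\F\le C\ln(2+\D)$ for axially symmetric functions which are bounded near the axis and the boundary. The key step shows that small discs in the meridian half-plane carry at most the mass $8\pi$, up to an error that is polynomially small in their radius. We combine this with a localized logarithmic Hardy--Littlewood--Sobolev inequality, which is proved in the appendix.

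This estimate makes $\sqrt\D$ integrable up to the blow-up time. The integral is small if the initial energy is low, so hardly any mass is displaced. In Section~\ref{sec:point} we deduce pointwise bounds in a layer around $N_{2\delta}$ and then in all of $\Omega\setminus N_{2\delta}$. These are the bounds assumed in Section~\ref{sec:ineq}, so a continuity argument gives Theorem~\ref{th:crit}. The general strategy of shielding a lower-dimensional singularity from the axis is familiar from \cite{Ra,HNS}. Theorems~\ref{th:struct} and~\ref{th:ring} are proved in Sections~\ref{sec:struct} and~\ref{sec:ring}.

\section{A logarithmic energy--dissipation inequality}\label{sec:ineq}
In this section and the next, we fix $\Sigma$ and $\delta$ as in Theorem~\ref{th:crit}. We also fix $\phi\in C_c^\infty(\R^2;[0,1])$ with $\phi=1$ on $\Sigma_{2\delta}$ and $\operatorname{supp}\phi\subset\Sigma_{3\delta}$. Open balls in $\R^n$ are denoted by $B_r(x)$ and open discs in $\R^2$ by $\DD_r(y)$.

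We use the same letter for an axially symmetric function of $x$ and the corresponding function of $y=\Pi x$. For such functions,
\[
\int\varphi\,\mathrm dx=\int a\varphi\,\mathrm dy,\qquad|\nabla_x\varphi|=|\nabla_y\varphi|,\qquad\Delta_x\varphi=\Delta_y\varphi+\frac{n-2}{y_1}\partial_{y_1}\varphi.
\]
The weight $a$ is smooth and positive on the compact set $\Sigma_{5\delta}$.

Set
\[
f:=\Delta v-v+u,\qquad g:=\frac{\nabla u}{\sqrt u}-\sqrt u\,\nabla v,\qquad\D:=\frac1\tau\intom f^2+\intom|g|^2,\qquad\Lambda:=2+\D.
\]
Solutions of \eqref{KS} satisfy the well-known relations (see \cite{NSY})
\begin{align}\label{eq:basic}
\intom u=\intom u_0,\qquad\intom v\le\max\Big\{\intom u_0,\intom v_0\Big\},\qquad\frac{\mathrm d}{\mathrm dt}\F(u,v)=-\D.
\end{align}

The next three lemmas do not involve time. They concern arbitrary positive, axially symmetric pairs $(u,v)\in C^1(\ombar)\times C^2(\ombar)$ with $\partial_\nu v=0$ and
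\begin{align}\label{eq:K}
\intom u\le K,\qquad u+v+|\nabla v|\le K\quad\text{in }\Omega\setminus N_{2\delta}.
\end{align}
Their constants depend only on $\Omega,\tau,\Sigma,\delta$ and $K$. We begin with a Pohozaev-type estimate, for which $n\ge3$ is essential.

\begin{lemma}\label{lm:poho}
There is $C>0$ such that $\intom|\nabla v|^2+\intom v^2+\intom uv\le C\Lambda$.
\end{lemma}
\begin{proof}
The matrix field $\mathcal T:=(u-\frac12|\nabla v|^2-\frac12v^2)I+\nabla v\otimes\nabla v$ satisfies
\[
\nabla\cdot\mathcal T=\nabla u+(\Delta v-v)\nabla v=\sqrt u\,g+f\nabla v.
\]
Testing with $X(x):=\phi(\Pi x)\,x$ gives
\[
-\intom\mathcal T:DX=\intom(\sqrt u\,g+f\nabla v)\cdot X.
\]
In $N_{2\delta}$ we have $-\mathcal T:DX=\frac{n-2}2|\nabla v|^2+\frac n2v^2-nu$. Outside $N_{2\delta}$, the field $\mathcal T$ is bounded by \eqref{eq:K}. Therefore
\[
\intom|\nabla v|^2+\intom v^2\le c_1\big(1+\|g\|_{L^2}+\|f\|_{L^2}\|\nabla v\|_{L^2}\big).
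\]
The claim follows from Young's inequality and the identity $\intom uv=\intom(|\nabla v|^2+v^2+fv)$.
\end{proof}

The next lemma is the core of this section. We use the symmetrization of the drift term known from planar parabolic--elliptic systems \cite{SS}. Our test field is the projection onto a disc. Since it is monotone, we need no information on the mass surrounding that disc.

\begin{lemma}\label{lm:8pi}
There is $C>0$ such that
\[
\int_{\DD_\rho(y_0)}\phi u\,\mathrm dy\le8\pi+C\sqrt\rho\,\Lambda\qquad\text{for all }y_0\in\R^2\text{ and }\rho\in(0,\tfrac12].
\]
\end{lemma}
\begin{proof}
In this proof, all derivatives, integrals and norms refer to $y\in\R^2$. The compactly supported functions $\sigma:=\phi u$ and $w:=\phi v$ solve
\begin{align}\label{eq:planar}
-\Delta w=\sigma+h,\qquad\nabla\sigma=\sigma\nabla w+F,
\end{align}
where
\begin{align*}
h&:=\phi\Big(\frac{n-2}{y_1}\partial_{y_1}v-v-f\Big)-2\nabla\phi\cdot\nabla v-v\Delta\phi,\\
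F&:=\phi(\nabla u-u\nabla v)+u\nabla\phi+\phi u\big((1-\phi)\nabla v-v\nabla\phi\big).
\end{align*}
By \eqref{eq:K} and Lemma~\ref{lm:poho},
\begin{align}\label{eq:err1}
\|\nabla w\|_{L^2}+\|h\|_{L^2}+\|h\|_{L^{4/3}}+\|F\|_{L^1}\le c_1\sqrt\Lambda.
\end{align}
With $E:=-\frac1{2\pi}\ln|\cdot|$ we have $w=E*\sigma+\psi$, where $\psi:=E*h$. The Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities give
\begin{align}\label{eq:err2}
\|D^2\psi\|_{L^2}+\|\nabla\psi\|_{L^4}\le c_2\sqrt\Lambda.
\end{align}

The relations \eqref{eq:planar}--\eqref{eq:err2} are invariant under translations, so we may assume $y_0=0$. Let $R:=2\rho\le1$ and
\[
X(y):=y\min\Big\{1,\frac R{|y|}\Big\},\qquad\kappa(y,z):=\frac{(X(y)-X(z))\cdot(y-z)}{|y-z|^2}.
\]
Then $|X|\le R$ and $\|DX\|_{L^4}\le c_3\sqrt R$. Moreover, $\nabla\cdot X$ equals $2$ for $|y|<R$ and $R/|y|$ for $|y|>R$. We test the second equation in \eqref{eq:planar} with $X$ and symmetrize the term containing $E*\sigma$. This yields
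\begin{align}\label{eq:sym}
\frac1{4\pi}\iint\kappa(y,z)\sigma(y)\sigma(z)=\int\sigma\,\nabla\cdot X+\int\sigma\nabla\psi\cdot X+\int F\cdot X.
\end{align}
By the first equation in \eqref{eq:planar},
\begin{align*}
\int\sigma\nabla\psi\cdot X&=\int\nabla w\cdot\nabla(\nabla\psi\cdot X)-\int h\nabla\psi\cdot X\\
&\le\|\nabla w\|_{L^2}\big(R\|D^2\psi\|_{L^2}+\|DX\|_{L^4}\|\nabla\psi\|_{L^4}\big)+R\|h\|_{L^{4/3}}\|\nabla\psi\|_{L^4}.
\end{align*}
Hence the last two terms in \eqref{eq:sym} add up to at most $c_4\sqrt R\,\Lambda$.

As $X$ is the projection onto a convex set, we have $\kappa\ge0$. Clearly $\kappa=1$ if $|y|,|z|<R$. Now let $|y|\ge R$ and $|z|<R/2$, and let $z_\parallel$ and $z_\perp$ be the coordinates of $z$ along and across $y/|y|$. Then
\[
\kappa(y,z)=\frac{(R-z_\parallel)(|y|-z_\parallel)+z_\perp^2}{(|y|-z_\parallel)^2+z_\perp^2}\ge\frac{R-z_\parallel}{|y|-z_\parallel}\ge\frac R{2|y|}.
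\]
We abbreviate
\[
m:=\int_{|y|<R/2}\sigma,\qquad M:=\int_{|y|<R}\sigma,\qquad J:=\int_{|y|\ge R}\frac R{|y|}\,\sigma.
\]
Since $\kappa$ is symmetric, \eqref{eq:sym} implies
\[
\frac{M^2+mJ}{4\pi}\le2M+J+c_4\sqrt R\,\Lambda.
\]
If $m<4\pi$, there is nothing to prove. Otherwise the terms containing $J$ can be dropped. Multiplying by $4\pi/M\le1$, we then obtain $m\le M\le8\pi+c_4\sqrt R\,\Lambda$.
\end{proof}

Thus the entropy almost compensates the attractive part of the energy on all scales below a negative power of $\Lambda$. The remaining scales contribute only a logarithm.

\begin{lemma}\label{lm:log}
There is $C_0>0$ such that $-\F(u,v)\le C_0\ln\Lambda$.
\end{lemma}
\begin{proof}
Let $\sigma:=u\mathbf 1_{N_{2\delta}}$ and $w:=\phi v$, now regarded as functions on $\R^n$, and set
\begin{align}\label{eq:HZ}
H:=\int\sigma\ln_+\sigma\,\mathrm dx,\qquad Z:=\int\sigma w\,\mathrm dx-\frac12\int|\nabla w|^2\,\mathrm dx.
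\end{align}
By \eqref{eq:K} we have $\F(u,v)\ge H-Z-c_1$. Lemma~\ref{lm:poho} gives $Z\le\intom uv\le c_2\Lambda$.

Choose $\rho:=\delta\Lambda^{-4}$. By Lemma~\ref{lm:8pi}, $\int_{\DD_\rho(y_0)}\sigma\,\mathrm dy\le8\pi+c_3/\Lambda$ for all $y_0$. Lemma~\ref{lm:hls} therefore shows that
\[
Z\le\Big(1+\frac{c_4}\Lambda\Big)H+c_4\ln\Lambda.
\]
Dividing by $1+c_4/\Lambda$, we find
\[
Z-H\le\frac{c_4}\Lambda Z_++c_4\ln\Lambda\le c_2c_4+c_4\ln\Lambda.
\]
Since $\ln\Lambda\ge\ln2$, the claim follows.
\end{proof}

For solutions of \eqref{KS}, this has the following consequence.

\begin{lemma}\label{lm:ode}
Let $(u_0,v_0)\in\I$, let $T\in(0,\tmax]$ be finite, and suppose that \eqref{eq:K} holds for all $t\in(0,T)$. Then
\begin{align}\label{eq:len}
\int_0^T\sqrt\Lambda\,\mathrm dt\le2C_0\exp\Big(\frac{\F(u_0,v_0)+2T}{2C_0}\Big).
\end{align}
Moreover, there is $C>0$, which may depend on the solution and on $T$, such that
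\begin{align}\label{eq:tail}
\int_{T-s}^T\sqrt\Lambda\,\mathrm dt\le C\sqrt{s\ln\tfrac1s}\qquad\text{for }0<s\le\min\{T,\tfrac12\}.
\end{align}
\end{lemma}
\begin{proof}
Let $z(t):=-\F(u(\cdot,t),v(\cdot,t))-2(T-t)$. By \eqref{eq:basic} and Lemma~\ref{lm:log}, $z'=\Lambda\ge\mathrm e^{z/C_0}$. Hence $\sqrt\Lambda\le z'\mathrm e^{-z/(2C_0)}$, and an integration gives \eqref{eq:len}.

Integrating $1\le z'\mathrm e^{-z/C_0}$ over $(t,T)$ yields $T-t\le C_0\mathrm e^{-z(t)/C_0}$. Consequently,
\[
\int_0^t\Lambda=z(t)-z(0)\le c_1\ln\frac1{T-t}\qquad\text{if }0<T-t\le\min\{T,\tfrac12\}.
\]
We apply the Cauchy--Schwarz inequality on each interval $(T-2^{1-j}s,\,T-2^{-j}s)$, $j\ge1$. This bounds the left-hand side of \eqref{eq:tail} by $\sum_{j\ge1}\big(2^{-j}s\cdot c_1(j+1)\ln\frac1s\big)^{1/2}$, as required.
\end{proof}

\section{Pointwise estimates away from the concentration region}\label{sec:point}
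Throughout this section, $(u,v)$ solves \eqref{KS} with data in $\I$. Constants depend only on $\Omega,\tau,\Sigma,\delta$ and $A$. Our aim is to verify \eqref{eq:K} as long as $\int\sqrt\Lambda\,\mathrm dt$ is small.

This integral controls the displacement of mass. Indeed, $u_t=\nabla\cdot(\sqrt u\,g)$ implies
\begin{align}\label{eq:transport}
\Big|\intom\varphi u(\cdot,t_2)-\intom\varphi u(\cdot,t_1)\Big|\le\|\nabla\varphi\|_{L^\infty}\Big(\intom u_0\Big)^{1/2}\int_{t_1}^{t_2}\sqrt\Lambda\,\mathrm dt
\end{align}
for Lipschitz functions $\varphi$ and $0\le t_1<t_2<\tmax$.

Axial symmetry enters through the estimate
\begin{align}\label{eq:morrey}
\int_{B_r(x)}u\,\mathrm dx\le|S^{n-2}|\,r^{n-2}\int_{\DD_r(\Pi x)}u\,\mathrm dy\qquad\text{for }x\in N_{4\delta},\ r\le\delta.
\end{align}
To see it, note that $\Pi$ is $1$-Lipschitz. Moreover, $\Gamma_y\cap B_r(x)$ lies in the boundary of a convex subset of an $(n-1)$-dimensional ball of radius $r$. Its $\Hm$-measure is therefore at most $|S^{n-2}|r^{n-2}$.

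We first show that small mass in the meridian half-plane implies pointwise bounds. The proof evaluates a weighted version of $u$ at its maximum, as in \cite{Sch}.

\begin{lemma}\label{lm:eps}
For every $A>0$ there are $\eps_0,C>0$ with the following property. Let $x_0\in N_{3\delta}$, $t_0\in(0,\tmax)$ and $R\in(0,\delta]$. Suppose that $\intom u_0+\intom v_0\le A$, that $u_0+v_0+|\nabla v_0|\le A$ in $B_{2\delta}(x_0)$, and that
\begin{align}\label{eq:small}
\int_{\DD_R(\Pi x_0)}u(y,t)\,\mathrm dy\le\eps_0\qquad\text{for all }t\in[(t_0-R^2)_+,t_0].
\end{align}
Then $u\le CR^{-2}$ and $v+|\nabla v|\le CR^{-1}$ at $(x_0,t_0)$.
\end{lemma}
\begin{proof}
Write $Q_r(x,t):=\overline{B_r(x)}\times[(t-r^2)_+,t]$. We claim that there are $c_1,c_2\ge1$ such that
\begin{align}
(v+|\nabla v|)(x,t)&\le c_1\Big(\frac1r+r\|u\|_{L^\infty(Q_r(x,t))}\Big),\label{eq:locv}\\
u(x,t)&\le A+c_2\Big(r^{-n-2}\iint_{Q_r(x,t)}u+r\|u\nabla v\|_{L^\infty(Q_r(x,t))}\Big)\label{eq:locu}
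\end{align}
whenever $|x-x_0|\le\delta$, $t\in[0,\tmax)$ and $r\in(0,\delta]$.

\emph{Proof of \eqref{eq:locv}.} Let $\zeta\in C_c^\infty(B_\delta(x);[0,1])$ be a translate of a fixed cutoff function, with $\zeta=1$ in $B_{\delta/2}(x)$. Then
\[
(\tau\partial_t-\Delta+1)(\zeta v)=\zeta u-2\nabla\cdot(v\nabla\zeta)+v\Delta\zeta\qquad\text{in }\R^n\times(0,\tmax).
\]
The fundamental solution $P(\xi,s)$ of this operator satisfies $P+|\nabla P|\le c(|\xi|+\sqrt s)^{-n-1}$ for $|\xi|\le1$. For $|\xi|\ge\delta/2$, its spatial derivatives of order at most two are bounded by $c\mathrm e^{-s/\tau}$. Since $\intom v\le A$, Duhamel's formula gives
\[
(v+|\nabla v|)(x,t)\le c+c\int_0^t\int_{B_\delta(x)}\frac{u(\xi,s)}{(|x-\xi|+\sqrt{t-s})^{n+1}}\,\mathrm d\xi\,\mathrm ds.
\]
The part of the integral over $Q_r(x,t)$ is at most $cr\|u\|_{L^\infty(Q_r(x,t))}$. By \eqref{eq:morrey} and the mass bound, $\int_{B_\varrho(x)\cap B_\delta(x)}u\le c\varrho^{n-2}$ for all $\varrho>0$. Hence the part over $Q_{2^{j+1}r}(x,t)\setminus Q_{2^jr}(x,t)$ is at most $c/(2^jr)$. Summing over $j\ge0$ yields \eqref{eq:locv}.

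\emph{Proof of \eqref{eq:locu}.} Now take a cutoff function $0\le\zeta\le1$ which is supported in $B_r(x)\times(t-r^2,t]$ and equals $1$ in $B_{r/2}(x)\times[t-\frac{r^2}4,t]$. We choose it such that $|\nabla\zeta|^2+|\Delta\zeta|+|\zeta_t|\le cr^{-2}$. Then
\begin{align}\label{eq:cutu}
(\partial_t-\Delta)(\zeta u)=(\zeta_t+\Delta\zeta)u-2\nabla\cdot(u\nabla\zeta)-\nabla\cdot(\zeta u\nabla v)+u\nabla v\cdot\nabla\zeta.
\end{align}
Let $G$ be the backward heat kernel with pole $(x,t)$. On the support of the derivatives of $\zeta$ we have $G+r|\nabla G|\le cr^{-n}$. In addition, $\iint_{Q_r(x,t)}|\nabla G|\le cr$. Since $\zeta u\le A$ at time $(t-r^2)_+$, Duhamel's formula gives \eqref{eq:locu}.

\emph{Conclusion.} Set $\theta:=1/(80c_1c_2)$ and $\eps_0:=\theta^2/(4c_2|S^{n-2}|)$. On $Q_R(x_0,t_0)$ we use the weight
\[
d(x,t):=R-\max\{|x-x_0|,\sqrt{t_0-t}\}.
\]
Let $W:=\max d^2u$ be attained at $(x_1,t_1)$, and suppose that $W\ge16$. Then $\lambda:=u(x_1,t_1)^{-1/2}$ satisfies $\lambda\le\frac14d(x_1,t_1)$.

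Hence $Q_{2\lambda}(x_1,t_1)$ is contained in $Q_R(x_0,t_0)$, and in this smaller cylinder we have $d\ge\frac12d(x_1,t_1)$ and $u\le4\lambda^{-2}$. By \eqref{eq:locv} with $r=\lambda$, it follows that $|\nabla v|\le5c_1/\lambda$ in $Q_\lambda(x_1,t_1)$. We now use \eqref{eq:locu} with $r=\theta\lambda$, together with \eqref{eq:morrey} and \eqref{eq:small}, and obtain
\[
\lambda^{-2}\le A+\Big(\frac{c_2|S^{n-2}|\eps_0}{\theta^2}+20c_1c_2\theta\Big)\lambda^{-2}=A+\tfrac12\lambda^{-2}.
\]
Thus $W\le\lambda^{-2}\le2A$.

In any case, $W\le\max\{16,2A\}$ and $u\le4WR^{-2}$ in $Q_{R/2}(x_0,t_0)$. Applying \eqref{eq:locv} with $r=R/2$ completes the proof.
\end{proof}

This lemma provides a layer around $N_{2\delta}$ in which the solution is bounded. For a short time, the layer shields the rest of the domain, including the axis.

\begin{lemma}\label{lm:ext}
For every $A>0$ there are $\eta\in(0,1)$ and $K\ge A$ with the following property. If \eqref{eq:data} holds and $T\in(0,\tmax]$ satisfies $\int_0^T\sqrt\Lambda\,\mathrm dt\le\eta$, then \eqref{eq:K} holds for all $t\in(0,T)$.
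\end{lemma}
\begin{proof}
Note that $T\le\eta$ because $\Lambda\ge2$. Let $x_0\in N_{3\delta}\setminus N_{2\delta}$, so that $B_{2\delta}(x_0)\cap N_0=\emptyset$. For $R\le\delta$, we apply \eqref{eq:transport} to $\varphi(y):=\min\{1,(2-|y-\Pi x_0|/R)_+\}$ and obtain
\[
\int_{\DD_R(\Pi x_0)}u(y,t)\,\mathrm dy\le c\Big(R^2+\frac\eta R\Big)\qquad\text{for }t\in[0,T).
\]
We first fix $R$ and then take $\eta$ so small that the right-hand side is at most $\eps_0$. Lemma~\ref{lm:eps} yields
\begin{align}\label{eq:layer}
u+v+|\nabla v|\le c_1\qquad\text{in }(N_{3\delta}\setminus N_{2\delta})\times[0,T).
\end{align}
The constant $c_1$ does not change if $\eta$ is decreased further.

The function $\chi:=1-\phi\circ\Pi$ is smooth, vanishes in $N_{2\delta}$ and equals $1$ outside $N_{3\delta}$. The product $\chi u$ solves \eqref{eq:cutu} with $\zeta=\chi$. The function $\tilde v:=\chi(v-v_0)$ vanishes initially and solves
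\[
\tau\tilde v_t-\Delta\tilde v=\Delta(\chi v_0)+\chi(u-v)-2\nabla\chi\cdot\nabla v-v\Delta\chi.
\]
Both satisfy homogeneous Neumann conditions. On bounded time intervals, the Neumann heat semigroup obeys \cite[Lemma~1.3]{W10}
\[
\|\mathrm e^{s\Delta}h\|_{W^{1,\infty}}\le cs^{-3/4}\|h\|_{L^{2n}},\qquad\|\mathrm e^{s\Delta}\nabla\cdot F\|_{L^\infty}\le cs^{-3/4}\|F\|_{L^{2n}},
\]
the latter for fields with $F\cdot\nu=0$ on $\partial\Omega$. Consider the continuous function
\[
Y(t):=1+\sup_{(\Omega\setminus N_{2\delta})\times[0,t]}(u+v+|\nabla v|).
\]
Duhamel's formula, \eqref{eq:data} and \eqref{eq:layer} give $c_2\ge1+A$ such that
\[
Y(t)\le c_2+c_2t^{1/4}Y^2(t)\qquad\text{for }t\in[0,T).
\]
If $4c_2^2\eta^{1/4}<1$, then $Y$ cannot take the value $2c_2$. Since $Y(0)\le c_2$, the claim follows with $K:=2c_2$.
\end{proof}

Lemmas~\ref{lm:ode} and~\ref{lm:ext} each supply the hypothesis of the other.

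\begin{proof}[Proof of Theorem~\ref{th:crit}]
Let $\eta$ and $K$ be given by Lemma~\ref{lm:ext}, and let $C_0$ be the corresponding constant from Lemma~\ref{lm:log}. Set
\[
T:=\sup\Big\{t\in(0,\tmax):\int_0^t\sqrt\Lambda\le\eta\Big\}\in(0,1).
\]
By Lemma~\ref{lm:ext}, \eqref{eq:K} holds in $(0,T)$. Hence Lemma~\ref{lm:ode} gives
\begin{align}\label{eq:length}
T\le\int_0^T\sqrt\Lambda\,\mathrm dt\le2C_0\exp\Big(\frac{\F(u_0,v_0)+2}{2C_0}\Big).
\end{align}
If $-\F(u_0,v_0)$ is large enough, the right-hand side is less than $\eta$. The definition of $T$ then forces $T=\tmax$. Now \eqref{eq:length} is the asserted bound for $\tmax$, and \eqref{eq:K} shows that $\B\subset N_{2\delta}$.
\end{proof}

\section{Structure of the singularity}\label{sec:struct}
In this section we fix a solution as in Theorem~\ref{th:struct}, and constants may depend on it. We set $T:=\tmax$ and $\Sigma:=\Pi(\B)$, and we choose $\delta\in(0,\frac12]$ with $\Sigma_{5\delta}\subset\Omega'$. We take $A$ so large that the conditions on the initial data in Lemma~\ref{lm:eps} hold for every $x_0\in N_{3\delta}$, and let $\eps_0$ be the corresponding constant.

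\begin{lemma}\label{lm:limit}
As $t\nearrow T$, the functions $u(\cdot,t)$ and $v(\cdot,t)$ converge in $C^2_{\mathrm{loc}}(\ombar\setminus\B)$ to limits $U$ and $V$. Furthermore, $u(\cdot,t)$ converges weakly-$*$ to a finite measure $\mu$ on $\ombar$.

Let $\bar\mu:=a^{-1}\Pi_*\mu$, which is a measure on $\Omega'$. Then there is $C>0$ such that
\begin{align}\label{eq:disc}
\int_{\DD_r(y_0)}u(y,t)\,\mathrm dy\le\bar\mu(\DD_{2r}(y_0))+\frac Cr\sqrt{s\ln\tfrac1s}
\end{align}
for all $y_0\in\Sigma_{3\delta}$, $r\in(0,\delta]$, $0<s\le\min\{T,\frac12\}$ and $t\in[T-s,T)$.
\end{lemma}
\begin{proof}
On compact subsets of $\ombar\setminus\B$, the function $u$ is bounded uniformly in time. Since $\intom v$ is bounded, local estimates for the linear second equation show the same for $v$ and $\nabla v$.

We may now apply local H\"older and Schauder estimates \cite{LSU} alternately to the two equations, as in \cite[Lemma~4.3]{W20} and \cite[Lemma~4.3]{Fu}. For each compact $S\subset\ombar\setminus\B$, they bound $u$ and $v$ in $C^{2+\gamma,1+\gamma/2}(S\times[\frac T2,T))$ for some $\gamma\in(0,1)$. This proves the first claim.

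In particular, \eqref{eq:K} holds in $(0,T)$ for some $K$, so \eqref{eq:tail} is available. By \eqref{eq:transport}, $\intom\varphi u(\cdot,t)$ converges for every Lipschitz function $\varphi$. As the mass is bounded, this defines $\mu$. Finally, \eqref{eq:disc} follows from \eqref{eq:transport} and \eqref{eq:tail} with $\varphi:=a^{-1}\min\{1,(2-|\cdot-y_0|/r)_+\}$.
\end{proof}

We can now read off the blow-up set from the limit measure.

\begin{lemma}\label{lm:finite}
Every $q\in\Sigma$ satisfies $\bar\mu(\{q\})\ge\eps_0/2$. In particular, $\Sigma$ is finite. Moreover, \eqref{eq:profile} holds.
\end{lemma}
\begin{proof}
Suppose that $q\in\Sigma$ and $\bar\mu(\{q\})<\eps_0/2$. Choosing first $r$ and then $s$ small, we can make the right-hand side of \eqref{eq:disc} with $y_0=q$ at most $\eps_0$. Then Lemma~\ref{lm:eps} applies with $R:=\min\{\frac r2,\sqrt{s/2}\}$ whenever $|\Pi x_0-q|<\frac r2$ and $t_0\in(T-\frac s2,T)$. Thus $u$ is bounded near $\Gamma_q$, a contradiction. Since $\bar\mu(\Sigma)<\infty$, the set $\Sigma$ is finite.

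Next fix $d_0\le\min\{\delta,\mathrm e^{-1}\}$ with $\bar\mu(\Sigma_{2d_0}\setminus\Sigma)\le\eps_0/2$. Let $x\in\Omega$ be such that $d:=\operatorname{dist}(x,\B)=\operatorname{dist}(\Pi x,\Sigma)$ lies in $(0,d_0)$. Then $\DD_d(\Pi x)\subset\Sigma_{2d_0}\setminus\Sigma$. For $\gamma\in(0,\frac12)$, the number $s:=\gamma d^2/\ln\frac1d$ satisfies
\[
s\ln\tfrac1s\le\gamma\big(3+\ln\tfrac1\gamma\big)d^2.
\]
Hence we can fix a small $\gamma$, independent of $x$, such that \eqref{eq:disc} gives
\[
\int_{\DD_{d/2}(\Pi x)}u(y,t)\,\mathrm dy\le\eps_0\qquad\text{for }t\in[T-s,T).
\]
Lemma~\ref{lm:eps} with $R:=\sqrt{s/2}\le d/2$ yields $u(x,t)\le2C/s$ for $t\in(T-\frac s2,T)$. This proves \eqref{eq:profile} for $d<d_0$. In the remaining region, $U$ is bounded.
\end{proof}

To improve the lower bound to $8\pi$, we localize the energy, as was done for planar domains in \cite{NSS}.

\begin{lemma}\label{lm:lower}
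Every $q\in\Sigma$ satisfies $\bar\mu(\{q\})\ge8\pi$.
\end{lemma}
\begin{proof}
Suppose not. By \eqref{eq:disc} and Lemma~\ref{lm:finite}, there are $r\in(0,\delta]$, $m<8\pi$ and $t_1\in(0,T)$ such that $\DD_{3r}(q)\cap\Sigma=\{q\}$ and
\begin{align}\label{eq:sub}
\int_{\DD_r(q)}u(y,t)\,\mathrm dy\le m\qquad\text{for }t\in[t_1,T).
\end{align}
Let $\zeta\in C_c^\infty(\DD_{2r}(q);[0,1])$ equal $1$ in $\DD_r(q)$, and set
\[
e:=u\ln u-u-uv+\tfrac12|\nabla v|^2+\tfrac12v^2.
\]
Integrating by parts and using Young's inequality, we get
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\intom\zeta^2e&=-\intom\zeta^2\big(|g|^2+\tau v_t^2\big)-2\intom\zeta\nabla\zeta\cdot\big((\ln u-v)\sqrt u\,g+v_t\nabla v\big)\\
&\le\intom|\nabla\zeta|^2\Big(u(\ln u-v)^2+\frac1\tau|\nabla v|^2\Big).
\end{align*}
The functions $u$, $v$ and $\nabla v$ are bounded where $r\le|\Pi x-q|\le2r$. Hence $\intom\zeta^2e$ is bounded from above on $[t_1,T)$.

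Define $H$ and $Z$ by \eqref{eq:HZ} with $\sigma:=u\mathbf 1_{\Pi^{-1}(\DD_r(q))}$ and $w:=\zeta v$. The bound just obtained implies $H\le Z+c_1$. On the other hand, \eqref{eq:sub} and Lemma~\ref{lm:hls}, applied with a fixed small $\rho$, give $Z\le\vartheta H+c_2$ with some $\vartheta<1$.

Therefore $H$ is bounded on $[t_1,T)$, and the functions $u(\cdot,t)$ are uniformly integrable near $\Gamma_q$. It follows that $\mu(\Gamma_q)=0$, which contradicts Lemma~\ref{lm:finite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:struct}]
By Lemma~\ref{lm:finite}, $\Sigma=\{q_1,\dots,q_\ell\}$ is finite and \eqref{eq:profile} holds. Lemma~\ref{lm:limit} gives the convergence in $C^2_{\mathrm{loc}}$ and shows that $\mu=U\,\mathrm dx$ outside $\B$. Since $\mu$ is axially symmetric, its restriction to $\Gamma_{q_i}$ equals $m_i\Hm|_{\Gamma_{q_i}}$ with $m_i=\bar\mu(\{q_i\})$. This proves \eqref{eq:measure}, and $m_i\ge8\pi$ by Lemma~\ref{lm:lower}.
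\end{proof}

\section{Existence of solutions blowing up on a single ring}\label{sec:ring}
It remains to find data of very low energy whose mass near $\Gamma_p$ is too small for two rings.

\begin{proof}[Proof of Theorem~\ref{th:ring}]
Let $M:=8\pi+\frac\eps2$. Choose $\delta\in(0,\frac\eps4)$ so small that $\Sigma:=\overline{\DD_\delta(p)}$ satisfies
\[
\Sigma_{5\delta}\subset\Omega'\qquad\text{and}\qquad\int_{\Sigma_{3\delta}}u_*\,\mathrm dy<\frac\eps4.
\]
Fix $0\le\beta\in C_c^\infty(\DD_1(0))$ with $\int\beta\,\mathrm dy=1$, and $\zeta\in C_c^\infty(\DD_\delta(p);[0,1])$ with $\zeta=1$ in $\DD_{\delta/2}(p)$. For $\lambda\in(0,\frac\delta2)$ set
\[
u_\lambda:=u_*+\frac M{\lambda^2}\beta\Big(\frac{y-p}\lambda\Big),\qquad v_\lambda:=v_*+2\zeta(y)\ln\frac1{\lambda^2+|y-p|^2}.
\]
These pairs belong to $\I$ and agree with $(u_*,v_*)$ outside $N_0$. We have $\|u_\lambda-u_*\|_{L^1(\Omega)}=Ma(p)+O(\lambda)$. For some $A$ independent of $\lambda$, they satisfy \eqref{eq:data} with $A-1$ in place of $A$.

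Write $L:=\ln\frac1\lambda$. Since $a(y)=a(p)+O(|y-p|)$,
\[
\frac12\intom\big(|\nabla v_\lambda|^2+v_\lambda^2\big)=8a(p)\int_{\DD_{\delta/2}(0)}\frac{|z|^2\,\mathrm dz}{(\lambda^2+|z|^2)^2}+O(1)=16\pi a(p)L+O(1).
\]
The set $\Pi^{-1}(\DD_\lambda(p))$ carries the mass $Ma(p)+O(\lambda)$. In this set, $v_\lambda\ge4L-2\ln2$ and $\ln u_\lambda\le2L+O(1)$, whereas $u_\lambda=u_*$ outside it. Therefore
\[
\F(u_\lambda,v_\lambda)\le2(8\pi-M)a(p)L+O(1)\to-\infty\qquad\text{as }\lambda\searrow0.
\]

For $b>0$, let $\mathcal O_b$ be the interior in $\I$ of the set of all data which satisfy \eqref{eq:data} as well as
\[
\F(u_0,v_0)<-b\qquad\text{and}\qquad\int_{\Sigma_{3\delta}}u_0\,\mathrm dy<M+\frac\eps4.
\]
Since $\F$ is continuous on $\I$, we have $(u_\lambda,v_\lambda)\in\mathcal O_b$ for all sufficiently small $\lambda$.

Let $b$ be large and consider any data in $\mathcal O_b$. Theorem~\ref{th:crit} gives $\tmax<\eps$ and $\B\subset N_{2\delta}$. Hence Theorem~\ref{th:struct} applies, and all $q_i$ satisfy $|q_i-p|\le3\delta<\eps$. We use \eqref{eq:transport} with $\varphi:=\phi/a$, where $\phi$ is the cutoff function from Section~\ref{sec:ineq}. Together with \eqref{eq:measure} and \eqref{eq:length}, this shows that
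\[
8\pi\ell\le\sum_{i=1}^\ell m_i\le\int_{\Sigma_{3\delta}}u_0\,\mathrm dy+c\,\mathrm e^{-b/(2C_0)},
\]
where $c$ and $C_0$ depend neither on $b$ nor on the data. For large $b$, the right-hand side is less than $8\pi+\eps<16\pi$. Since $\B\ne\emptyset$, we conclude that $\ell=1$ and $8\pi\le m_1<8\pi+\eps$. Thus $\mathcal O:=\mathcal O_b$ has all the asserted properties.
\end{proof}

\appendix
\section{A localized logarithmic Hardy--Littlewood--Sobolev inequality}
The sharp logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL,Bec} states that
\begin{align}\label{eq:loghls}
\iint\omega(y)\omega(z)\ln\frac1{|y-z|}\,\mathrm dy\,\mathrm dz\le\frac m2\Big(\int\omega\ln\omega\,\mathrm dy+m(1+\ln\pi-\ln m)\Big)
\end{align}
for all bounded, compactly supported $\omega\ge0$ on $\R^2$ with $m:=\int\omega\,\mathrm dy>0$. We need a version for axially symmetric functions in which only the mass in small discs matters. It is related to the improved Moser--Trudinger inequalities for spread-out measures \cite{ChL}. For our purposes it is important that localizing to the scale $\rho$ costs only $\ln\frac1\rho$.

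\begin{lemma}\label{lm:hls}
Let $\Sigma$ and $\delta$ be as in Theorem~\ref{th:crit}, and let $K>0$. Then there is $C>0$ with the following property. Let $\sigma\ge0$ be a bounded, measurable, axially symmetric function which vanishes outside $N_{3\delta}$ and satisfies $\int\sigma\,\mathrm dx\le K$. For $\rho\in(0,\delta]$ set
\[
m_\rho:=\sup_{y_0\in\R^2}\int_{\DD_\rho(y_0)}\sigma\,\mathrm dy.
\]
Then every $w\in C_c^1(\R^n)$ satisfies
\[
\int\sigma w\,\mathrm dx-\frac12\int|\nabla w|^2\,\mathrm dx\le(1+C\rho)\frac{m_\rho}{8\pi}\int\sigma\ln_+\sigma\,\mathrm dx+C\ln\frac1\rho.
\]
\end{lemma}
\begin{proof}
Let $Z$ denote the left-hand side, set $k:=n-2$, and let $\mathcal N(x):=|x|^{-k}/(k|S^{k+1}|)$ be the Newtonian kernel. Since $\int\sigma w=\int\nabla(\mathcal N*\sigma)\cdot\nabla w$, Young's inequality gives
\[
Z\le\frac12\int|\nabla\mathcal N*\sigma|^2\,\mathrm dx=\frac12\int\sigma\,(\mathcal N*\sigma)\,\mathrm dx.
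\]

Let $y\ne z$ belong to $\Sigma_{3\delta}$. For $x\in\Gamma_y$ and $\xi\in\Gamma_z$ we have $|x-\xi|^2=|y-z|^2+y_1z_1s^2$, where $s:=|x'/y_1-\xi'/z_1|\in[0,2]$. Using $k|S^{k+1}|=2\pi|S^{k-1}|$ and writing $d:=|y-z|/\sqrt{y_1z_1}$, we compute
\[
\int_{\Gamma_z}\mathcal N(x-\xi)\,\mathrm d\Hm(\xi)=\frac1{2\pi}\Big(\frac{z_1}{y_1}\Big)^{k/2}\int_0^2\frac{s^{k-1}(1-s^2/4)^{(k-2)/2}}{(d^2+s^2)^{k/2}}\,\mathrm ds.
\]
The last integral is at most
\[
\frac1k+\ln_+\frac2d+\int_0^2\big|(1-s^2/4)^{(k-2)/2}-1\big|\,\frac{\mathrm ds}s,
\]
and the final term is finite for every $k\ge1$. Also, $(z_1/y_1)^{k/2}\le1+c_1|y-z|$. The potential of $\Gamma_z$ at $x$ is therefore at most $\frac1{2\pi}\ln\frac1{|y-z|}+c_2$, and so
\begin{align}\label{eq:red}
Z\le\frac1{4\pi}\iint a(y)\sigma(y)\sigma(z)\ln\frac1{|y-z|}\,\mathrm dy\,\mathrm dz+c_3.
\end{align}

Next we apply \eqref{eq:loghls} to $\omega:=\sigma\mathbf 1_{\DD_\rho(y_0)}$. Since $m(1+\ln\pi-\ln m)\le\pi$ for all $m>0$, this yields
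\[
\frac1{4\pi}\iint_{\DD_\rho(y_0)^2}\sigma(y)\sigma(z)\ln\frac1{|y-z|}\,\mathrm dy\,\mathrm dz\le\int_{\DD_\rho(y_0)}\Big(\frac{m_\rho}{8\pi}\sigma\ln_+\sigma+\frac\sigma8\Big)\,\mathrm dy.
\]
The integrand on the left is nonnegative because $\rho\le\frac12$. We multiply by $a(y_0)/(\pi\rho^2)$ and integrate over $y_0\in\Sigma_{4\delta}$. If $y\in\Sigma_{3\delta}$ and $|y-y_0|<\rho$, then both $a(y)/a(y_0)$ and its reciprocal are at most $1+c_4\rho$. Moreover,
\[
|\DD_\rho(y)\cap\DD_\rho(z)|\ge\big(\pi\rho^2-2\rho|y-z|\big)_+\ge\pi\rho^2\Big(1-\frac{|y-z|}\rho\Big)_+.
\]
Fubini's theorem thus gives
\begin{multline}\label{eq:avg}
\frac1{4\pi}\iint a(y)\sigma(y)\sigma(z)\Big(1-\frac{|y-z|}\rho\Big)_+\ln\frac1{|y-z|}\,\mathrm dy\,\mathrm dz\\
\le(1+c_4\rho)^2\Big(\frac{m_\rho}{8\pi}\int\sigma\ln_+\sigma\,\mathrm dx+\frac K8\Big).
\end{multline}
Finally, $\ln\frac1r\le(1-\frac r\rho)_+\ln\frac1r+\ln\frac1\rho+1$ for all $r>0$. Inserting this into \eqref{eq:red} and using \eqref{eq:avg} proves the lemma.
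\end{proof}

\begin{thebibliography}{99}\footnotesize
\bibitem{Bec} W.~Beckner. Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality. \emph{Ann. of Math.} 138 (1993).
\bibitem{BBTW} N.~Bellomo, A.~Bellouquid, Y.~Tao, M.~Winkler. Toward a mathematical theory of Keller--Segel models of pattern formation in biological tissues. \emph{Math. Models Methods Appl. Sci.} 25 (2015).
\bibitem{BB} M.~D.~Betterton, M.~P.~Brenner. Collapsing bacterial cylinders. \emph{Phys. Rev. E} 64 (2001).
\bibitem{BDPM} F.~Buseghin, J.~D\'avila, M.~del Pino, M.~Musso. Finite-time blow-up for the three dimensional axially symmetric Keller--Segel system. arXiv:2508.08103.
\bibitem{CNNZ} T.~T.~Cao, V.~T.~Nguyen, N.~Nouaili, H.~Zaag. Nonradial blowup for the 3D Keller--Segel system. arXiv:2612.48098.
\bibitem{CL} E.~Carlen, M.~Loss. Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$. \emph{Geom. Funct. Anal.} 2 (1992).
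\bibitem{ChL} W.~Chen, C.~Li. Prescribing Gaussian curvatures on surfaces with conical singularities. \emph{J. Geom. Anal.} 1 (1991).
\bibitem{CGMN} C.~Collot, T.-E.~Ghoul, N.~Masmoudi, V.~T.~Nguyen. Collapsing-ring blowup solutions for the Keller--Segel system in three dimensions and higher. arXiv:2112.15518.
\bibitem{Fu} M.~Fuest. Blow-up profiles in quasilinear fully parabolic Keller--Segel systems. \emph{Nonlinearity} 33 (2020).
\bibitem{HV} M.~A.~Herrero, J.~J.~L.~Vel\'azquez. A blow-up mechanism for a chemotaxis model. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 24 (1997).
\bibitem{HNS} T.~Y.~Hou, V.~T.~Nguyen, P.~Song. Axisymmetric type II blowup solutions to the three-dimensional Keller--Segel system. arXiv:2502.19775.
\bibitem{KS} E.~F.~Keller, L.~A.~Segel. Initiation of slime mold aggregation viewed as an instability. \emph{J. Theoret. Biol.} 26 (1970).
\bibitem{LSU} O.~A.~Lady\v zenskaja, V.~A.~Solonnikov, N.~N.~Ural'ceva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., 1968.
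\bibitem{LZ} K.~Lin, W.~Zhang. Finite-time blow-up criterion for the fully parabolic Keller--Segel system in higher dimension. arXiv:2612.01090.
\bibitem{MLL} X.~Mao, M.~Liu, Y.~Li. Logarithmic energy--dissipation estimates for radial chemotaxis systems in critical dimensions. arXiv:2611.37285.
\bibitem{Miz} N.~Mizoguchi. Finite-time blowup in Cauchy problem of parabolic-parabolic chemotaxis system. \emph{J. Math. Pures Appl.} 136 (2020).
\bibitem{NSS} T.~Nagai, T.~Senba, T.~Suzuki. Chemotactic collapse in a parabolic system of mathematical biology. \emph{Hiroshima Math. J.} 30 (2000).
\bibitem{NSY} T.~Nagai, T.~Senba, K.~Yoshida. Application of the Trudinger--Moser inequality to a parabolic system of chemotaxis. \emph{Funkcial. Ekvac.} 40 (1997).
\bibitem{Ra} P.~Rapha\"el. Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation. \emph{Duke Math. J.} 134 (2006).
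\bibitem{Sch} R.~Schoen. Analytic aspects of the harmonic map problem. In: \emph{Seminar on Nonlinear Partial Differential Equations}, Springer, 1984.
\bibitem{SS} T.~Senba, T.~Suzuki. Chemotactic collapse in a parabolic-elliptic system of mathematical biology. \emph{Adv. Differential Equations} 6 (2001).
\bibitem{W10} M.~Winkler. Aggregation vs.\ global diffusive behavior in the higher-dimensional Keller--Segel model. \emph{J. Differential Equations} 248 (2010).
\bibitem{W13} M.~Winkler. Finite-time blow-up in the higher-dimensional parabolic--parabolic Keller--Segel system. \emph{J. Math. Pures Appl.} 100 (2013).
\bibitem{W20} M.~Winkler. Blow-up profiles and life beyond blow-up in the fully parabolic Keller--Segel system. \emph{J. Anal. Math.} 141 (2020).
\end{thebibliography}
\end{document}
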